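\documentclass[reqno,12pt]{amsart}

\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\abs}[1]{\lvert {#1} \rvert}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\D}{{\mathbb{D}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\sC}{{\mathcal{C}}}
\newcommand{\sL}{{\mathcal{L}}}
\newcommand{\sU}{{\mathcal{U}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title{Chow and Remmert--Stein theorems for real-analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a real-analytic function on complex projective $n$-space that
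vanishes on a complex analytic germ of dimension greater than $n/2$ vanishes on
its Zariski closure, and that such germs sweep out a semialgebraic set. The
bound $n/2$ is optimal for $n=2$ and for all odd $n$. We deduce this result
from a local theorem: complex varieties of large dimension in the zero set of a
real-analytic function extend across a small complex subvariety on which the
function is not defined. For Levi-flat hypersurfaces the subvariety may have
any codimension at least four, and this bound is optimal as well.
\end{abstract}

\maketitle

\section{Introduction} \label{section:intro}

Let $S$ be a real-analytic subvariety of a complex manifold. By a
\emph{complex germ in $S$} we mean an irreducible germ of a complex subvariety
contained in $S$. Write $A_p(S)$ for the set of points at which there is a
complex germ in $S$ of dimension at least $p$. Adamus, Randriambololona, and
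Shafikov~\cite{ARS} proved that $A_p(S)$ is closed and semianalytic. By a
theorem of Diederich and Forn\ae ss~\cite{DF}, $A_1(S)$ is empty when $S$ is a
compact subvariety of $\C^N$. In this article we ask what happens in the
complex projective space $\bP^n$, where $S$ may well contain algebraic
varieties.

The most studied case is that of Levi-flat hypersurfaces. Let $H$ be a
real-analytic subvariety of real codimension one, and let $H^*$ be its
nonsingular part of top dimension. Then $H$ is called \emph{Levi-flat} if $H^*$
is foliated by complex hypersurfaces; see Burns and Gong~\cite{BG} and
Lebl~\cite{Lebl:sing}. Lins Neto~\cite{LN} proved that such an
$H \subset \bP^n$, $n \geq 3$, must be singular. One would like to know
whether the singular ones obey Chow's theorem. Are the leaves algebraic, and is
the closure of $H^*$ semialgebraic?

Our main result answers both questions for every set with a global
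real-analytic equation. Nothing is assumed about its dimension, its
singularities, or its Levi-form. Zariski closure and the word
\emph{algebraic} always refer to complex algebraic varieties, while
\emph{semialgebraic} refers to $\bP^n$ as a real algebraic manifold.

\begin{thm} \label{mainthm}
Let $r \colon \bP^n \to \R$ be real-analytic, let $S = \{ r = 0 \}$, and let
$p > n/2$.
\begin{enumerate}[(i)]
\item The Zariski closure of every complex germ in $S$ of dimension at least
$p$ is contained in $S$.
\item The maximal irreducible algebraic subvarieties of $S$ of dimension at
least $p$ have bounded degree.
\item The set $A_p(S)$ is semialgebraic.
\end{enumerate}
\end{thm}

Chow's theorem is usually proved by applying the Remmert--Stein theorem at the
vertex of a cone. As Lebl points out in~\cite{Lebl:grass}, this step is the one
that fails for real-analytic sets: the cone over $S$ is real-analytic at the
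vertex only if $S$ is real algebraic. We show that the vertex is nevertheless
removable for the large complex varieties in the cone. The statement is local,
needs no homogeneity, and imposes no growth condition on $r$.

\begin{thm} \label{thm:local}
Let $U \subset \C^N$ be open and let $E \subset U$ be a complex subvariety of
dimension at most $k$, where $k \geq 0$. Let $r \colon U \setminus E \to \R$ be
real-analytic, let $S = \{ r = 0 \}$, and suppose that
\begin{equation}
2p \geq N+k+2 .
\end{equation}
Then every point of $E$ is the center of a ball $B \subset U$ with the
following property. Each complex germ in $S$ of dimension at least $p$ at a
point of $B \setminus E$ is contained in a closed complex subvariety
$W \subset B$ with $W \subset S \cup E$.
\end{thm}

At a point where $r$ is real-analytic, the same conclusion holds for all $p$.
That is a lemma of Diederich and Forn\ae ss~\cite{DF}, on which the study of
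the singular set in~\cite{Lebl:sing} rests.

Theorem~\ref{thm:local} lets us allow an exceptional set in
Theorem~\ref{mainthm} too, see Theorem~\ref{thm:general}. For Levi-flat
hypersurfaces we obtain the following result. We put $\dim \emptyset = -1$, so
that the corollary covers $E = \emptyset$ when $n \geq 3$.

\begin{cor} \label{cor:lf}
Let $E \subset \bP^n$ be algebraic with $\dim E \leq n-4$. Let $H$ be a
possibly singular Levi-flat hypersurface that is the zero set of a
real-analytic function on $\bP^n \setminus E$. Then the leaves of $H^*$ lie in
algebraic hypersurfaces of bounded degree, and the closure of $H^*$ in $\bP^n$
is semialgebraic.
\end{cor}

We also obtain a strengthening of Lins Neto's theorem.

\begin{cor} \label{cor:smooth}
A compact nonsingular real-analytic hypersurface in $\bP^n$ contains no complex
germ of dimension greater than $n/2$.
\end{cor}

The hypotheses are tested in \S~\ref{section:examples}. Part (i) of
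Theorem~\ref{mainthm} fails for $p = \lfloor n/2 \rfloor$ when $n=2$ and when
$n \geq 3$ is odd. We leave open the case $p = n/2$ for even $n \geq 4$. Part
(i) also fails, for $n \geq 5$, if $S$ is only required to have local
equations. For $p = N-1$, Theorem~\ref{thm:local} requires $E$ to have
codimension at least four, and it fails in codimension three for every
$N \geq 3$. Note that Theorem~\ref{thm:local} extends the complex varieties in
$S$; we do not claim that $A_p(S)$ is semianalytic at the points of $E$.

Earlier Chow-type theorems concern Levi-flat sets and assume that the leaves
are algebraic, or that there is a holomorphic foliation with special
properties. Lebl~\cite{Lebl:proj} proved that an irreducible Levi-flat
$H \subset \bP^n$ is semialgebraic if it has infinitely many compact leaves and
has local meromorphic first integrals. Fern\'andez-P\'erez, Mol, and
Rosas~\cite{FMR} reached this conclusion when the leaves are algebraic and the
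singular set has dimension at most $2n-4$. Recently Sc\'ardua~\cite{Scardua}
obtained rational first integrals for foliations tangent to $H$ under
conditions on the dicritical singularities. For Levi-flat sets of higher
codimension see Ni and Wolfson~\cite{NW} and Bretas, Fern\'andez-P\'erez, and
Mol~\cite{BFM}. In $\bP^2$ there are counterexamples. Lebl~\cite{Lebl:grass}
found a nonalgebraic Levi-flat hypersurface whose leaves are lines, and
Alkateeb and Rebelo~\cite{AR} found singular Levi-flat hypersurfaces with dense
leaves.

The idea of the proof is as follows. Let $R(z,w)$ be the complexification of
$r$, which exists only near the diagonal. A maximal complex germ in $S$
continues to a singular, possibly nonclosed, leaf $L$. We have $R(z,w)=0$ when
$z$ and $w$ are close \emph{along $L$}. Suppose that any pair of points of $L$
that are close \emph{in the ambient space} can be deformed, through close
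pairs, to a pair of equal points. Then $R(z,w) = 0$ for all close pairs. Each
return of $L$ near $w$ then lies in the Segre variety of $w$, and it follows
that $L$ is closed. The required deformation is provided by
Proposition~\ref{prop:conn}. It is a local connectedness theorem in the spirit
of Fulton and Hansen~\cite{FH}, for maps that need not be proper. We prove it
with the bumping method of Andreotti and Grauert~\cite{AG} and with a Hartogs
figure argument of the kind used to extend analytic sets, see~\cite{Siu}.

\section{Segre varieties} \label{section:segre}

For complex spaces, normalization, and branched coverings we refer
to~\cite{GR,Whitney}. Complex spaces are reduced, and a finite map is a proper
holomorphic map with finite fibers. We write $X^c$ for the space $X$ with the
conjugate complex structure.

In this section and the next, $X$ is a complex manifold of dimension $N$,
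$r \colon X \to \R$ is real-analytic, and $S = \{ r=0 \}$. There is an open
neighborhood $\sU$ of the diagonal in $X \times X$ and a function
$R \colon \sU \to \C$, holomorphic in the first variable and antiholomorphic in
the second, such that $R(z,z) = r(z)$.

A \emph{small ball} is a ball $B$, relatively compact in a coordinate chart,
with $\overline{B} \times \overline{B} \subset \sU$. On $B \times B$ we have
$R(w,z) = \overline{R(z,w)}$. For any set $G \subset B$ let
\begin{equation}
G^\perp := \{ z \in B : R(z,w) = 0 \text{ for all } w \in G \} .
\end{equation}
This is the intersection of the Segre varieties of the points of $G$, and it is
a closed complex subvariety of $B$. The first lemma is the argument of
Diederich and Forn\ae ss~\cite{DF}; see also \cite[\S~5]{Lebl:sing}.

\begin{lemma} \label{lemma:DF}
Let $B$ be a small ball.
\begin{enumerate}[(i)]
\item If $G \subset B$ and $R = 0$ on $G \times G$, then
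$G \subset G^{\perp\perp} \subset S$.
\item If $V \subset S \cap B$ is an irreducible locally closed complex
subvariety, then $R = 0$ on $V \times V$.
\end{enumerate}
In particular, every complex germ in $S$ at a point of $B$ is contained in an
irreducible closed complex subvariety of $B$ that lies in $S$.
\end{lemma}

\begin{proof}
The symmetry of $R$ gives $G \subset G^{\perp\perp}$. In (i) we have
$G \subset G^\perp$, so $G^{\perp\perp} \subset G^\perp$. Hence $R(z,z) = 0$
for $z \in G^{\perp\perp}$. In (ii), $R$ is holomorphic on the connected
manifold $V_{reg} \times V_{reg}^c$ and vanishes on the diagonal, which is
maximally totally real. For the last claim take a suitable irreducible
component of $V^{\perp\perp}$.
\end{proof}

The next lemma is needed only to bound degrees.

\begin{lemma} \label{lemma:bound}
Let $B \subset \C^N$ be a small ball. There is a constant $C$ such that for
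every $G \subset B$ and every complex affine subspace $\Lambda \subset \C^N$,
the set $G^\perp \cap \Lambda$ has at most $C$ isolated points.
\end{lemma}

\begin{proof}
For fixed $j$, the sets $G^\perp \cap \Lambda$, where $G$ has at most $j$
elements, form a globally subanalytic family, because $R$ is real-analytic near
$\overline{B} \times \overline{B}$. By analytic cell
decomposition~\cite{DM}, each member of such a family is a union of a bounded
number, say at most $C_j$, of connected real-analytic submanifolds. So
$G^\perp \cap \Lambda$ has at most $C_j$ isolated points. A connected
real-analytic submanifold contained in a complex variety lies in one of its
irreducible components. Taking $\Lambda = \C^N$, we see that $G^\perp$ has at
most $C_j$ irreducible components.

Now let $G$ be arbitrary. We define finite sets $G_i \subset G$, starting with
$G_0 = \emptyset$. Call an irreducible component of $G_i^\perp$ \emph{bad} if
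it is not contained in $G^\perp$. For each bad component pick $w \in G$ such
that $R(\cdot,w)$ does not vanish identically on it, and add these points to
$G_i$ to form $G_{i+1}$. Every bad component of $G_{i+1}^\perp$ is properly
contained in a bad component of $G_i^\perp$. Therefore
$G_{N+1}^\perp = G^\perp$. If $G_i$ has at most $j$ elements, then $G_{i+1}$
has at most $j+C_j$. Thus the size of $G_{N+1}$ is bounded independently of
$G$, and the first paragraph applies.
\end{proof}

\section{Leaves}

A complex germ in $S$ is \emph{maximal} if it is not properly contained in
another complex germ in $S$ at the same point. A \emph{plaque} of a small ball
$B$ is a maximal element among the irreducible closed complex subvarieties of
$B$ that lie in $S$. A \emph{branch} of a variety is an irreducible component
of one of its germs.

\begin{lemma} \label{lemma:plaque}
A complex germ in $S$ at a point of a small ball $B$ is maximal if and only if
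it is a branch of a plaque of $B$. This plaque is unique.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:DF}, every complex germ in $S$ is contained in a branch of
a plaque, and a maximal germ must equal that branch. Conversely, let $V$ be a
branch of a plaque $W$, and let $V' \supset V$ be a complex germ in $S$. Any
plaque that contains $V'$ contains an open subset of $W$, and so it equals $W$.
Hence $V' = V$. Uniqueness follows in the same way.
\end{proof}

The plaques fit together into a space whose map to $X$ need not be proper. It
has the following weaker property.

\begin{defn}
A holomorphic map $F \colon Z \to P$ from a complex space to a complex manifold
is \emph{evenly finite} if $P$ is covered by open sets $O$ such that
$F \colon A \to O$ is finite for every connected component $A$ of $F^{-1}(O)$.
\end{defn}

There may be infinitely many components $A$, and no uniformity among them is
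required. The property is preserved by taking products, and by restricting over
an open subset of $P$.

Let $\sL_q$ be the set of all maximal complex germs in $S$ of dimension $q$,
and let $f \colon \sL_q \to X$ send a germ to its base point. The points of the
normalization of a variety correspond to its branches. So by
Lemma~\ref{lemma:plaque}, for each small ball $B$ the set $f^{-1}(B)$ is the
disjoint union of the normalizations of the $q$-dimensional plaques of $B$.
Since normalization is local, the resulting complex structures agree on
overlaps. Thus $\sL_q$ is a normal Hausdorff complex space of pure dimension
$q$, possibly with uncountably many components, and $f$ is evenly finite. The
connected components of $\sL_q$ are the \emph{leaves} of $S$ of dimension $q$.

We will recognize closed leaves by the following criterion.

\begin{lemma} \label{lemma:closed}
Let $A$ be a union of plaques of a small ball $B$, and suppose that $R = 0$ on
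$A \times A$. Then $A$ is a union of irreducible components of
$A^{\perp\perp}$. In particular, $A$ is a closed complex subvariety of $B$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:DF}, $A \subset A^{\perp\perp} \subset S$. Each of the
plaques lies in an irreducible component of $A^{\perp\perp}$, and equals it by
maximality.
\end{proof}

\section{Pseudoconcave boundaries}

In this section $P$ is a complex manifold, $Z$ is a normal complex space of
pure dimension $m \geq 2$, and $F \colon Z \to P$ is evenly finite. We say that
a smooth real function is \emph{concave enough} at a point of $P$ if its
Levi-form there has at least
\begin{equation}
\dim P - m + 2
\end{equation}
negative eigenvalues. Here the Levi-form is the full complex Hessian, and
critical points are allowed.

\begin{lemma} \label{lemma:point}
Let $z_0 \in Z$. Suppose that $\psi$ vanishes at $F(z_0)$ and is smooth and
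concave enough near this point. Let $D = \{ \psi \circ F < 0 \}$. Then
$z_0 \in \overline{D}$, and $z_0$ has arbitrarily small neighborhoods $W$ such
that $W \cap D$ is connected.
\end{lemma}

\begin{proof}
Take coordinates $\zeta$ centered at $F(z_0)$. The germ of $F$ at $z_0$ is
finite, so its image is a germ $V$ of dimension $m$. Choose a linear subspace
$T = \{ \ell_1 = \cdots = \ell_{m-2} = 0 \}$ of codimension $m-2$ on which the
Levi-form of $\psi$ at $0$ is negative definite. This is an open condition on
$T$, so we may also assume that $V \cap T$ has dimension $2$. By Taylor's
formula there are $\kappa > 0$ and a holomorphic polynomial $Q$ with $Q(0) = 0$
such that
\begin{equation} \label{eq:taylor}
\psi(\zeta) \leq \Re Q(\zeta) - \kappa \abs{\zeta}^2
\qquad \text{for $\zeta \in T$ near $0$.}
\end{equation}
After adding a small generic quadratic form to $Q$ and decreasing $\kappa$, we
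may assume that $V \cap T \cap \{ Q = 0 \}$ is a curve. Pick a linear function
$\ell_0$ with an isolated zero on this curve. Then
\begin{equation}
g = (\ell_1,\ldots,\ell_{m-2},Q,\ell_0) \circ F
\end{equation}
is a finite germ $(Z,z_0) \to (\C^m,0)$. We restrict $g$ to a small
neighborhood of $z_0$, embedded in some affine space, on which it is a branched
covering of a polydisc with $g^{-1}(0) = \{ z_0 \}$. We take the neighborhood
so small that on its image under $F$ the estimate \eqref{eq:taylor} applies and
the Levi-form of $\psi$ is negative definite on $T$.

Write points of $\C^m$ as $(w,v) \in \C^{m-1} \times \C$, and let
$w_\delta = (0,\ldots,0,-\delta)$. By \eqref{eq:taylor}, for $\delta \geq 0$
the fiber of $g$ over $(w_\delta,v)$ lies in $D$, unless $\delta = 0$ and
$v=0$. In particular $z_0 \in \overline{D}$. Fix a small $\rho > 0$. As $g$ is
proper, there are a polydisc $\Delta \subset \C^{m-1}$ centered at $0$ and a
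polydisc $\Delta' \subset \Delta$ centered at some $w_\delta$ such that
$g^{-1}(K) \subset D$, where
\begin{equation}
K = \bigl( \Delta \times \{ \rho/2 < \abs{v} < \rho \} \bigr) \cup
\bigl( \Delta' \times \{ \abs{v} < \rho \} \bigr) .
\end{equation}
This is a Hartogs figure with hull
$\widehat{K} = \Delta \times \{ \abs{v} < \rho \}$. Let
$W = g^{-1}(\widehat{K})$. Every component of $W$ maps onto $\widehat{K}$ and
so contains $z_0$. Hence $W$ is connected, and it is irreducible by normality.

We claim that $g^{-1}(K)$ is connected. Let $d$ be the degree of $g$, and take
a holomorphic function $h$ on $W$ with $d$ distinct values on some fiber. Let
$\Pi$ be the characteristic polynomial of $h$. It is monic of degree $d$, with
coefficients holomorphic on $\widehat{K}$. If $g^{-1}(K)$ were disconnected, we
would have $\Pi = \Pi_1\Pi_2$ over $K$, with monic factors of degree less than
$d$. By Hartogs' theorem the factorization would extend to $\widehat{K}$. As
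$W$ is irreducible, $h$ would be a root of one of the factors on all of $W$,
contrary to the choice of $h$.

It remains to join an arbitrary $z \in W \cap D$ to $g^{-1}(K)$ within
$W \cap D$. The level set $\Gamma \subset W$ of $w \circ g$ through $z$ has
pure dimension one and is proper over the disc $\{ \abs{v} < \rho \}$. Suppose
that the component of $\Gamma \cap D$ containing $z$ stays over
$\{ \abs{v} \leq \rho/2 \}$. Then it is relatively compact in $\Gamma$, and
$\psi \circ F$ has a local minimum on $\Gamma$. But $F(\Gamma)$ lies in a
translate of $T$. So on each parametrized branch of $\Gamma$ the Laplacian of
$\psi \circ F$ is negative outside a discrete set, and there is no local
minimum. Thus the component meets $g^{-1}(K)$.
\end{proof}

We now move the boundary. Since $F$ is not proper, we do so over one small open
set at a time.

\begin{lemma} \label{lemma:sweep}
Let $\psi \colon P \to [-\infty,\infty)$ be continuous, and smooth where it is
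finite. Let $\eta \geq 0$ be smooth on $P$. Suppose that
\begin{equation}
K = \{ x \in \supp \eta : 0 \leq \psi(x) \leq \eta(x) \}
\end{equation}
is compact, and that $\psi - t\eta$ is concave enough at each point of $K$ for
all $t \in [0,1]$. Then distinct components of $F^{-1}(\{ \psi < 0 \})$ lie in
distinct components of $F^{-1}(\{ \psi < \eta \})$.
\end{lemma}

\begin{proof}
The conclusion says that every locally constant function on the smaller set
extends to a locally constant function on the larger set.

First suppose that $F$ is finite and $\eta$ has compact support. Put
$\psi_t = (\psi - t\eta) \circ F$, $D_t = \{ \psi_t < 0 \}$, and
$M = F^{-1}(\supp \eta)$. The set $M$ is compact, and the $D_t$ increase with
$t$ and agree outside $M$. The numbers $t \in [0,1]$ for which
$\pi_0(D_0) \to \pi_0(D_t)$ is injective form an interval containing $0$. This
interval contains its supremum $s$, because paths are compact. Suppose that
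$s < 1$.

Let $\Gamma = M \cap \{ \psi_s = 0 \}$. By Lemma~\ref{lemma:point}, each
$z \in \Gamma$ lies in the closure of exactly one component $c(z)$ of $D_s$,
and has a neighborhood that meets no other component. Hence $c(z)$ is locally
constant on the compact set $\Gamma$. We can therefore choose pairwise disjoint
open sets $O_c$, indexed by the components $c$ of $D_s$, which cover $\Gamma$
and satisfy $O_c \cap D_s \subset c$. The open sets $c \cup O_c$ are pairwise
disjoint. On the compact part of $M$ that they do not cover, $\psi_s$ is
positive. So they cover $D_t$ for $t$ slightly larger than $s$. Then
$\pi_0(D_s) \to \pi_0(D_t)$ is injective, which is a contradiction.

Next suppose that $F$ is evenly finite and that $\eta$ has compact support in
one of the open sets $O$ from the definition. We apply the first case to each
component of $F^{-1}(O)$ separately. These components are disjoint, and the two
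sets in the lemma agree away from $F^{-1}(\supp \eta)$. So the extensions of a
locally constant function fit together.

In general, choose finitely many smooth functions $\theta_j \geq 0$, each
compactly supported in such an $O$, so that $\theta = \sum \theta_j$ is at most
$1$ and equals $1$ near $K$. Then $\{ \psi < \theta\eta \} = \{ \psi < \eta \}$.
Consider the functions
\begin{equation} \label{eq:bumps}
\psi - \sum_j t_j \theta_j \eta ,
\qquad t_j \in [0,1], \quad \abs{t_i - t_j} \leq 1/\nu .
\end{equation}
They lie between $\psi - \eta$ and $\psi$, and near $K$ they differ from
$\psi - t_1 \eta$ by $O(1/\nu)$ in the $C^2$ norm. So for a large integer $\nu$
they are all concave enough on $K$. We pass from $\psi$ to $\psi - \theta\eta$
through the functions \eqref{eq:bumps}, raising the $t_j$ by $1/\nu$ one after
another in cyclic order. At each step the compact set in the hypothesis is
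contained in $K$, and the second case applies.
\end{proof}

\section{Neighborhoods of the diagonal}

We come to the connectedness theorem. The neighborhood $\sU$ in the statement
may shrink arbitrarily fast near $E$. It is essential that $B$ and $\sU'$ do
not depend on $Z$ or $F$.

\begin{prop} \label{prop:conn}
Let $U \subset \C^N$ be open and let $E \subset U$ be a complex subvariety with
$0 \in E$ and $\dim E \leq k < N$. Let $\sU$ be an open neighborhood of the
diagonal in $(U \setminus E)^2$. There exist a ball $B \subset U$ centered at
$0$ and an open neighborhood $\sU' \subset \sU$ of the diagonal in
$(B \setminus E)^2$ with the following property.

Let $Z$ be a normal complex space of pure dimension $m \geq N+k+2$, and let
$F \colon Z \to (U \setminus E)^2$ be evenly finite. If two points of
$F^{-1}(\sU')$ lie in the same component of
$F^{-1}\bigl((B \setminus E)^2\bigr)$, then they lie in the same component of
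$F^{-1}(\sU)$.
\end{prop}

\begin{proof}
Shrink $U$ so that it lies in the unit ball and $E = \{ h = 0 \}$ for a
holomorphic map $h$ with $\abs{h} \leq 1$. The function $u = \log \abs{h}^2$ is
nonpositive, smooth, and plurisubharmonic on $U \setminus E$. After a unitary
change of coordinates, $0$ is isolated in $E \cap \{ x' = 0 \}$, where
$x = (x',x'') \in \C^k \times \C^{N-k}$. So there is a domain
\begin{equation}
\Omega = \{ \abs{x'} < \alpha, \ \abs{x''} < \beta \} \subset\subset U
\end{equation}
such that $E$ misses the face $\{ \abs{x'} \leq \alpha, \abs{x''} = \beta \}$.
Let $s_0$ be the maximum of $-u$ on this face. If $k=0$, all references to $x'$
are to be ignored.

Choose a smooth nondecreasing function $\lambda \geq 0$ so large that
$e^{3-\lambda(0)}$ is less than the square of the distance from
$\overline{\Omega}$ to $\partial U$, and
\begin{equation} \label{eq:lambda}
x \in \overline{\Omega} \setminus E, \quad
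\abs{x-y}^2 \leq e^{2-\lambda(-u(x))}
\qquad \Longrightarrow \qquad (x,y) \in \sU .
\end{equation}
This is possible because the sets $\overline{\Omega} \cap \{ -u \leq s \}$ are
compact in $U \setminus E$. Put $\varphi_0 = \lambda(-u)$ and
$C = \lambda(s_0)+2$. Let $B \subset \Omega \cap \{ \abs{x'} < \alpha/2 \}$ be
a ball centered at $0$ whose squared diameter is less than $e^{-C-1}$, and let
\begin{equation}
\sU' = \bigl\{ (x,y) \in (B \setminus E)^2 :
\log \abs{x-y}^2 - u(y) + \varphi_0(x) < 0 \bigr\} .
\end{equation}

Now let $F$ be given, together with a path in $Z$ that lies over
$(B \setminus E)^2$ and joins two points of $F^{-1}(\sU')$. The path lies over
$G \times G$ for some compact $G \subset B \setminus E$. We will enlarge a
neighborhood of the diagonal until it contains $G \times G$.

Choose $a \in (0,1]$ with $-au \leq 1$ on $G$. Choose $s_1 \geq 0$ and a smooth
nondecreasing $\mu \geq 0$ such that $\mu(-u) = 0$ on $G$ and
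$\mu \geq \lambda$ on $[s_1,\infty)$. Choose a smooth $b(x') \geq 0$ that
vanishes for $\abs{x'} \leq \alpha/2$ and equals $\lambda(s_1)$ for
$\abs{x'} = \alpha$. The function
\begin{equation}
\varphi_2 = C + \mu(-u) + b(x')
\end{equation}
equals $C$ on $G$. It is at least $\varphi_0+2$ where $-u \geq s_1$, and also
on $\partial \Omega \setminus E$. Hence $\varphi_2 \geq \varphi_0+1$ on
$\Omega \setminus E$ outside a compact subset.

Let $\chi(s,t)$ be a regularized minimum: a smooth concave function,
nondecreasing in each variable, with $\min(s,t) - 1 \leq \chi \leq \min(s,t)$,
and with $\chi = \min(s,t)$ for $\abs{s-t} \geq 1$. Put
$\varphi_1 = \chi(\varphi_0,\varphi_2)$. Then $\varphi_0 - \varphi_1$ is
nonnegative and has compact support in $\Omega \setminus E$. Also
$\varphi_1 \geq \lambda(0)-1$ everywhere, and $\varphi_1 \leq C$ on $G$.

On $P = (\Omega \setminus E) \times (U \setminus E)$ define
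\begin{equation}
\psi_j(x,y) = \log \abs{x-y}^2 - \abs{x}^2 - \abs{y}^2 - a u(y)
+ \varphi_j(x), \qquad j=0,1 .
\end{equation}
By our choices,
\begin{equation} \label{eq:inclusions}
\sU' \subset \{ \psi_0 < 0 \} \subset \sU
\qquad \text{and} \qquad
G \times G \subset \{ \psi_1 < 0 \} .
\end{equation}
Thus it suffices to verify the hypotheses of Lemma~\ref{lemma:sweep} over $P$,
with $\psi = \psi_0$ and $\eta = \varphi_0(x) - \varphi_1(x)$.

On the set $K$ of that lemma, $x$ stays in a compact subset of
$\Omega \setminus E$, and the inequality $\psi_1 \leq 0$ gives
\begin{equation}
\abs{x-y}^2 \leq e^{3-\lambda(0)} \abs{h(y)}^{2a} .
\end{equation}
So $y$ stays in a compact subset of $U$. It also stays away from $E$, since
$h(y) \to 0$ would force $x-y \to 0$. Therefore $K$ is compact.

Fix $(x,y) \in K$, so that $x \neq y$. Let $T$ be the space of tangent vectors
$(\xi,\tau) \in \C^N \times \C^N$ such that
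\begin{equation}
\xi - \tau \in \C \, (x-y), \qquad \xi' = 0, \qquad \partial u(x) \, \xi = 0 .
\end{equation}
Then $\dim T \geq (N+1)-k-1 = N-k$. The Levi-forms of $\log \abs{x-y}^2$ and of
$b(x')$ vanish on $T$. Those of $-au(y)$, $\lambda(-u(x))$, and $\mu(-u(x))$
are nonpositive on $T$, because $u$ is plurisubharmonic, $\lambda$ and $\mu$
are nondecreasing, and $\partial u(x)\,\xi = 0$. As $\chi$ is concave and
nondecreasing, the Levi-form of $\varphi_1(x)$ is nonpositive on $T$ as well.
The term $-\abs{x}^2-\abs{y}^2$ now makes the Levi-form of every convex
combination of $\psi_0$ and $\psi_1$ negative definite on $T$. Finally,
$m \geq N+k+2$ gives $N-k \geq 2N-m+2$, so these functions are concave enough.
\end{proof}

\section{Leaves at the exceptional set}

We can now prove the local theorem.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that the given point of $E$ is the origin and that $p \leq N$.
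Then $k \leq N-2$ and $p > k$. Let $R$ and $\sU$ be as in
\S~\ref{section:segre} for $X = U \setminus E$, and take $B$ and $\sU'$ from
Proposition~\ref{prop:conn}.

It is enough to treat a maximal germ, say of dimension $q \geq p$. Such a germ
is a point of $\sL_q$. Let $L$ be the component of $f^{-1}(B \setminus E)$ that
contains it, and let $A = f(L) \subset S$. The space $Z = \sL_q \times \sL_q$
is normal of dimension $2q \geq N+k+2$, and $F = f \times f$ is evenly finite.

Let $x,y \in L$ with $F(x,y) \in \sU'$. Since $L \times L$ is connected,
Proposition~\ref{prop:conn} shows that $(x,y)$ and $(x,x)$ lie in the same
component of $F^{-1}(\sU)$. On this component $R \circ F$ is holomorphic for
the normal complex structure of $\sL_q \times \sL_q^c$. It vanishes near
$(x,x)$ by Lemma~\ref{lemma:DF}, so it vanishes at $(x,y)$ by the identity
theorem. We have proved that
\begin{equation}
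R = 0 \quad \text{on } (A \times A) \cap \sU' .
\end{equation}

Cover $B \setminus E$ by small balls $B_1$ with $B_1 \times B_1 \subset \sU'$.
Each $A \cap B_1$ is a union of plaques, and so is a closed subvariety of $B_1$
by Lemma~\ref{lemma:closed}. Hence $A$ is a closed complex subvariety of
$B \setminus E$ of pure dimension $q > k$. By the classical Remmert--Stein
theorem its closure $W$ in $B$ is a complex subvariety. It contains the given
germ and lies in $S \cup E$.
\end{proof}

Let $\sigma \colon \C^{n+1} \setminus \{0\} \to \bP^n$ be the projection. To
pass to projective space we use the standard argument from the proof of Chow's
theorem.

\begin{lemma} \label{lemma:cone}
Let $B \subset \C^{n+1}$ be a ball centered at $0$, let $W \subset B$ be a
closed complex subvariety, and let $z_0 \in B \setminus \{0\}$. Let $V$ be a
germ of a complex subvariety at $\sigma(z_0)$ with Zariski closure $Y$. If $W$
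contains the germ of $\sigma^{-1}(V)$ at $z_0$, then $W$ contains
$\sigma^{-1}(Y) \cap B$.
\end{lemma}

\begin{proof}
The set $W$ is the common zero set of a family of functions holomorphic on $B$.
Let $h = \sum h_j$ be the homogeneous expansion of one of them. For
$z \in \sigma^{-1}(V)$ near $z_0$, the series $\sum t^j h_j(z)$ vanishes for
$t$ near $1$. So every $h_j$ vanishes on $\sigma^{-1}(V)$, and hence on
$\sigma^{-1}(Y)$.
\end{proof}

\section{Transcendental leaves} \label{section:examples}

Here we verify the claims of optimality made in the introduction. We use a
theorem of Cartan~\cite{Cartan}: the zero set of a coherent sheaf of ideals of
real-analytic functions on $\R^M$ is the zero set of a single real-analytic
function. The same holds on $\bP^n$, which is a closed real-analytic
submanifold of some $\R^M$.

Our examples are built from one Levi-flat hypersurface. It comes from a Riccati
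foliation with Fuchsian monodromy, as do those of Alkateeb and
Rebelo~\cite{AR}. We describe an explicit model because we need a global
equation.

\begin{example} \label{ex:plane}
\emph{There is a Levi-flat hypersurface $H \subset \bP^2$ with a global
real-analytic equation, each of whose leaves has Zariski closure $\bP^2$.}

Let $\Gamma$ be the $(4,4,4)$ triangle group acting on the unit disc $\D$, with
quotient map $x \colon \D \to \bP^1$ branched over $0,1,\infty$. Let $\D'$ be
the set of unramified points. For $t \in \bP^1$, let $\beta_t$ be a meromorphic
one-form on the Riemann sphere whose only pole is a double pole at $t$. It is
unique up to a constant factor. Write $dx/x = a(\zeta) \, d\zeta$ on $\D$, and
put
\begin{equation}
\omega_t = d \log \frac{\beta_t}{dx/x}
= \left( \frac{2}{t-\zeta} - \frac{a'(\zeta)}{a(\zeta)} \right) d\zeta .
\end{equation}
Then $\gamma^* \omega_{\gamma t} = \omega_t$ for $\gamma \in \Gamma$. So the
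map $(\zeta,t) \mapsto \omega_t(\zeta)$ identifies
$\{ (\zeta,t) \in \D' \times \bP^1 : t \neq \zeta \} / \Gamma$ with the
cotangent bundle of $\bP^1 \setminus \{0,1,\infty\}$. The latter is an open
subset of the bundle of one-forms with logarithmic poles at $0,1,\infty$. This
bundle has degree one, so its total space is $\bP^2$ minus a point. Let $H$ be
the closure of the image of $\D' \times \partial \D$. Over
$\bP^1 \setminus \{0,1,\infty\}$ it is a circle bundle and a nonsingular
real-analytic Levi-flat hypersurface.

Near one of the three remaining fibers, move a corresponding ramification point
to $\zeta = 0$ by an automorphism of $\D$. Then $s = \zeta^4$ is a coordinate
on $\bP^1$, and $da/a = b(s) \, d\zeta/\zeta$ with $b$ holomorphic. With
$w = \zeta/(t-\zeta)$ we have $\omega_t = (2w - b(s)) \, ds/(4s)$. So $(s,w)$
are coordinates on the bundle, and $H$ is the zero set of
\begin{equation}
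\rho = \abs{w}^8 - \abs{s}^2 \abs{1+w}^8 .
\end{equation}
In particular, $H$ is a compact subset of the bundle. For $s \neq 0$ we have
$w \neq 0$ on $H$ and $\rho = \abs{w}^8 (1-\abs{t}^8)$, so $d\rho \neq 0$
there. Thus our local equations differ by nonvanishing factors on overlaps, and
Cartan's theorem gives a global equation. Every orbit of $\Gamma$ is dense in
$\partial \D$. So every leaf is dense in $H$, and its Zariski closure is
$\bP^2$.
\end{example}

\begin{example}
\emph{Theorem~\ref{thm:local} fails for $p = N-1$ and $k = N-3$.}
Take $E = \{ 0 \} \times \C^k \subset \C^3 \times \C^k$ and
$S = \sigma^{-1}(H) \times \C^k$. Suppose that a subvariety $W \subset B$
contains the germ of a leaf of $S$ at a point of $\C^3 \times \{0\}$. By
Lemma~\ref{lemma:cone}, $W$ contains $B \cap (\C^3 \times \{0\})$, which does
not lie in $S \cup E$.
\end{example}

For the last two examples let $X = \bP^2 \times \bP^{p-1}$, in its Segre
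embedding, and let $M = H \times \bP^{p-1}$. The set $M$ has real dimension
$2p+1$ and has a global equation $r$ on $X$. It contains complex germs of
dimension $p$ that are Zariski dense in $X$.

\begin{example}
\emph{Part (i) of Theorem~\ref{mainthm} fails for $n = 2p+1$, $p \geq 1$.}
Let $\pi \colon X \to \bP^{2p+1}$ be a general linear projection, or a linear
embedding if $p=1$. It is finite. The pairs consisting of a point of $X$ and a
point of its embedded tangent space form a variety of dimension $2p+2$, which
is the codimension of the center of projection. Hence $\pi$ is an immersion
outside a finite set. Moving $H$ by an automorphism of $\bP^2$, we may assume
that $\pi$ is an immersion along $M$.

For $x \in M$, let $J_x$ be the ideal of real-analytic germs $\varphi$ at
$\pi(x)$ such that $r$ divides $\varphi \circ \pi$ at $x$. It is generated by
the equations of the smooth sheet of $\pi(X)$ through $x$ and by an extension
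of $r$ from this sheet. So the products $\prod_{x \in M \cap \pi^{-1}(z)} J_x$
form a coherent sheaf of ideals, and $S = \pi(M)$ has a global equation. It
contains complex germs of dimension $p$ with Zariski closure $\pi(X)$. Since
$\pi(X)$ has real dimension $2p+2$, it is not contained in $S$.
\end{example}

\begin{example}
\emph{For $n \geq 5$, local equations do not suffice in
Theorem~\ref{mainthm}.}
Let $p = n-2 > n/2$, and let $\pi \colon X \to \bP^n$ be a general linear
projection. It is finite and birational onto a hypersurface. Let $D$ be a
proper algebraic subset of $\pi(X)$ that contains every point with more than
one preimage, and put $S = \pi(M) \cup D$. As before, $S$ contains complex
germs of dimension $p$ whose Zariski closure $\pi(X)$ is not in $S$.

To see that $S$ has local equations, let $x \in M$. The image under
$\pi \times \pi$ of the germ of $\{ R = 0 \} \subset X \times X^c$ at $(x,x)$
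is a complex analytic germ. Its trace on the diagonal is a real-analytic germ
that contains the image of the germ $(M,x)$ and lies in $S$. Near any point
$z$, the set $S$ is the union of $D$ and of the finitely many traces with
$\pi(x) = z$.
\end{example}

\section{Algebraic leaves}

For the rest of the paper, $E \subsetneq \bP^n$ is an algebraic subset of
dimension $k \geq -1$, the function $r \colon \bP^n \setminus E \to \R$ is
real-analytic, $S = \{ r = 0 \}$, and
\begin{equation} \label{eq:range}
2p \geq n+k+2 .
\end{equation}
In particular $p > k$. Let $R$ and $\sU$ be as in \S~\ref{section:segre}. We
say that an irreducible algebraic variety $Y$ \emph{belongs to $S$} if
$\dim Y \geq p$ and $Y \setminus E \subset S$.

The cone $\widehat{E} = \sigma^{-1}(E) \cup \{0\}$ has dimension $k+1$, and
$r \circ \sigma$ is real-analytic on $\C^{n+1} \setminus \widehat{E}$.
Inequality \eqref{eq:range} reads $2(p+1) \geq (n+1)+(k+1)+2$. Therefore our
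local results apply to cones over varieties of dimension at least $p$.

\begin{lemma} \label{lemma:zariski}
The Zariski closure of a complex germ in $S$ of dimension at least $p$ belongs
to $S$.
\end{lemma}

\begin{proof}
Let $B$ be the ball centered at $0$ that Theorem~\ref{thm:local} gives for
$r \circ \sigma$. The base point of the germ $V$ has a preimage $z_0 \in B$.
The germ of $\sigma^{-1}(V)$ at $z_0$ lies in a closed subvariety of $B$
contained in $\sigma^{-1}(S) \cup \widehat{E}$. Now apply
Lemma~\ref{lemma:cone}.
\end{proof}

\begin{lemma} \label{lemma:pairs}
There is an open neighborhood $\sU' \subset \sU$ of the diagonal in
$(\bP^n \setminus E)^2$ with the following property. Let $Y_1$ and $Y_2$ be
irreducible algebraic varieties of dimension at least $p$. If $R$ vanishes on a
branch of $Y_1 \times Y_2$ at a point of $\sU'$, then $R$ vanishes on
$(Y_1 \times Y_2) \cap \sU'$. In particular, $R = 0$ on
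$(Y \times Y) \cap \sU'$ whenever $Y$ belongs to $S$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:conn} to $\widehat{E}$ and
$\widehat{\sU} = (\sigma \times \sigma)^{-1}(\sU)$. We obtain a ball $B$ and a
neighborhood $\widehat{\sU}'$, and we put
$\sU' = (\sigma \times \sigma)(\widehat{\sU}')$.

Let $Z_j$ be the normalization of $\sigma^{-1}(Y_j \setminus E)$, and let $F$
be the natural finite map from $Z_1 \times Z_2$ to
$(\C^{n+1} \setminus \widehat{E})^2$. As $B$ is centered at $0$, the variety
$\sigma^{-1}(Y_j \setminus E) \cap B$ is irreducible. Hence
$F^{-1}\bigl((B \setminus \widehat{E})^2\bigr)$ is connected, and all of
$F^{-1}(\widehat{\sU}')$ lies in one component of $F^{-1}(\widehat{\sU})$. The
pullback of $R$ vanishes on a nonempty open subset of this component, and
therefore on all of it. The last claim follows from Lemma~\ref{lemma:DF}.
\end{proof}

Fix a linear subspace $\Lambda_0 \subset \bP^n$ of codimension $k+1$ that is
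disjoint from $E$. If $E$ is empty, then $\Lambda_0 = \bP^n$.

\begin{lemma} \label{lemma:degree}
The varieties that are maximal among those belonging to $S$ have bounded
degree.
\end{lemma}

\begin{proof}
Cover $\Lambda_0$ by finitely many small balls $B_i$ in affine charts, with
$B_i \times B_i \subset \sU'$. Let $C_i$ be the constants from
Lemma~\ref{lemma:bound}.

Let $Y$ be maximal, of dimension $q$. Its branches at points outside $E$ are
maximal germs. Indeed, the Zariski closure of a larger germ would belong to $S$
by Lemma~\ref{lemma:zariski} and would properly contain $Y$. So
$A_i = Y \cap B_i$ is a union of plaques. By Lemmas~\ref{lemma:pairs}
and~\ref{lemma:closed}, $A_i$ is a union of irreducible components of
$A_i^{\perp\perp}$. It meets the remaining components in a set of dimension
less than $q$.

Since $q \geq k+1$, the linear subspaces of codimension $q$ contained in
$\bigcup B_i$ form a nonempty open subset of the Grassmannian. Almost every
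such $\Lambda$ meets $Y$ in $\deg Y$ distinct points and misses the sets of
dimension less than $q$ just mentioned. Each of these points is then isolated
in some $A_i^{\perp\perp} \cap \Lambda$. Hence $\deg Y \leq \sum C_i$.
\end{proof}

\section{Proof of the Theorem}

Theorem~\ref{mainthm} is the case $E = \emptyset$ of the following statement.

\begin{thm} \label{thm:general}
Let $E \subsetneq \bP^n$ be algebraic of dimension $k \geq -1$, let
$r \colon \bP^n \setminus E \to \R$ be real-analytic, let $S = \{ r=0 \}$, and
let $2p \geq n+k+2$.
\begin{enumerate}[(i)]
\item The Zariski closure of every complex germ in $S$ of dimension at least
$p$ is contained in $S \cup E$.
\item The maximal irreducible algebraic subvarieties of $S \cup E$ of dimension
at least $p$ have bounded degree.
\item The set $A_p(S)$ is semialgebraic.
\end{enumerate}
\end{thm}

We use Kuhlmann's semiproper mapping theorem, see~\cite{Kuhlmann}
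or~\cite[Chapter~5]{Whitney}, in the following form. If
$\pi \colon \Xi \to Q$ is a holomorphic map of second countable complex spaces
and $\pi(\Xi) = \pi(K)$ for some compact $K \subset \Xi$, then $\pi(\Xi)$ is a
complex subvariety of $Q$.

\begin{proof}
Parts (i) and (ii) are Lemmas~\ref{lemma:zariski} and~\ref{lemma:degree}. They
show that $A_p(S)$ is the union of the sets $Y \setminus E$, where $Y$ belongs
to $S$ and has degree at most some fixed number. So it suffices to prove that
the union of all $Y$ belonging to $S$ of a given dimension $q$ and a given
degree $d$ is semialgebraic.

Let $\sC$ be the Chow variety of effective cycles of dimension $q$ and degree
$d$ in $\bP^n$. It is projective, and the relation $z \in \abs{a}$ between a
point and the support of a cycle is algebraic. Consider the set
\begin{equation}
\Sigma = \bigl\{ (a,b,z,w) \in \sC \times \sC \times \sU' :
z \in \abs{a}, \ w \in \abs{b}, \ R(z,w) = 0 \bigr\} .
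\end{equation}
With the conjugate structure in the variables $b$ and $w$, it is a complex
space, and the projection $\pi \colon \Sigma \to \sC \times \sC^c$ is
holomorphic. The fibers of $\pi$ have dimension at most $2q$. Let $\Xi$ be the
set of points at which the fiber has dimension $2q$. By the semicontinuity
theorem of Cartan and Remmert, $\Xi$ is a closed complex subvariety of
$\Sigma$. A point lies in $\Xi$ exactly when $R$ vanishes on a branch of
$\abs{a} \times \abs{b}$ at $(z,w)$. The set
\begin{equation}
K = \{ (a,b,z,w) \in \Xi : z = w \in \Lambda_0 \}
\end{equation}
is compact.

Let $(a,b) \in \pi(\Xi)$. By Lemma~\ref{lemma:pairs}, there are irreducible
components $Y_1$ of $\abs{a}$ and $Y_2$ of $\abs{b}$ such that $R = 0$ on
$(Y_1 \times Y_2) \cap \sU'$. As $2q - n \geq k+1$, there is a point
$z \in Y_1 \cap Y_2 \cap \Lambda_0$. Then $(a,b,z,z) \in K$. Hence
$\pi(\Xi) = \pi(K)$ is a complex subvariety of the projective variety
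$\sC \times \sC^c$, and it is algebraic by Chow's theorem.

It follows that $T = \{ a \in \sC : (a,a) \in \pi(\Xi) \}$ is real algebraic.
The reduced irreducible cycles form a Zariski open set $\sC_0 \subset \sC$. By
Lemma~\ref{lemma:pairs}, a cycle $a \in \sC_0$ lies in $T$ if and only if
$\abs{a}$ belongs to $S$. The union in question is therefore
$\bigcup_{a \in T \cap \sC_0} \abs{a}$, which is semialgebraic by the
Tarski--Seidenberg theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lf}]
For $p = n-1$ the hypothesis of Theorem~\ref{thm:general} is $k \leq n-4$. The
Zariski closure of a leaf lies in $H \cup E \neq \bP^n$. So it is a
hypersurface, it is maximal, and its degree is bounded. We have
$H^* \subset A_{n-1}(H) \subset H$, and $H \setminus H^*$ has dimension less
than $2n-1$. Hence the closure of $H^*$ equals the closure of the set of points
where the semialgebraic set $A_{n-1}(H)$ has local dimension $2n-1$. This
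closure is semialgebraic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
The hypersurface $M$ has a global equation by Cartan's theorem. If it contained
a complex germ of dimension greater than $n/2$, then by Theorem~\ref{mainthm}
it would contain an algebraic variety $Y$ with $\dim Y > n/2$. Since $\bP^n$ is
simply connected, $M$ is two-sided. So the flow of a vector field transverse to
$M$ moves $Y$ off itself. This is impossible, because the cohomology class of
$Y$ has nonzero square.
\end{proof}

\end{document}
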